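\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\Ent}{\mathsf H}
\newcommand{\sd}{\mathsf d}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\wh}{\widehat}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\title{Binary Code Bounds Beyond the Delsarte Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R_2(\delta)$ be the largest asymptotic rate of binary codes of relative
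distance $\delta$, and let $R_D(\delta)$ be the exponent of Delsarte's linear
program. The honeycomb and Horn--channel bounds of Gay, Jeronimo, and Liu
cannot go below $R_D$. Salmon has since computed $R_D$ exactly, and it is the
best upper bound known. We prove that
\[
 R_2(\delta)<R_D(\delta)\qquad\text{for every }0<\delta<\tfrac12 .
\]
Thus Delsarte's program is off by an exponential factor at every nontrivial
relative distance, and no linearity assumption is needed. In particular,
$R_2(\frac12-\frac1\pi)<\frac12$.

The proof shows that the distance distribution of a code attaining the Delsarte
rate would have to oscillate at a continuum of frequencies. A bilinear
character-sum estimate modulo a large prime then shows that no such code
oscillates on a certain interval of these frequencies. The resulting gap is
very small, and we do not determine $R_2$.
\end{abstract}

\tableofcontents

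\section{Introduction}

The rate--distance problem asks for the largest rate $R_2(\delta)$ of long
binary codes of relative distance $\delta$. The best lower bound is the
Gilbert--Varshamov rate $1-H_2(\delta)$ \cite{Gil52,Var57}. Since the work of
McEliece, Rodemich, Rumsey, and Welch (MRRW) \cite{MRRW77}, the best upper
bounds have been bounds on Delsarte's linear program \cite{Del73}.

The MRRW exponents were improved in 2026 by moving projections
\cite[Chapter~2]{OAI26}, by classical--quantum channels \cite{AG26}, and by the
honeycomb and Horn--channel constructions of Gay, Jeronimo, and Liu
\cite{GJL26}. Salmon \cite{Sal26a,Sal26b} then found the exact exponent
$R_D(\delta)$ of the linear program and showed that the channel bounds converge
to it. Further progress must therefore use a property of codes that Delsarte's
inequalities do not express. This leaves the following question.
\begin{center}
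\emph{Can a binary code come within a subexponential factor of Delsarte's bound?}
\end{center}

\subsection{An arithmetic obstruction and the main result}

We show that the answer is no, at every relative distance.

\paragraph{Flatness.}
Let $g_w$ be the number of pairs of codewords at distance $w$, divided by the
number expected in a random set of the same size. If the rate is $R_D(\delta)$,
then $g_w\le e^{o(n)}$ for $\delta n\le w\le(1-\delta)n$. This follows from
Delsarte's inequalities alone.

\paragraph{Oscillation.}
Although $g$ is essentially bounded on this range, it cannot be smooth. We
exhibit an arc of frequencies with the following property. If windowed sums of
$g_we^{i\theta w}$ are exponentially small for all $\theta$ in some subarc, then
a test polynomial may be exponentially large on that subarc at no cost, and the
rate bound improves.

\paragraph{The new constraint.}
For an actual code, these sums are averages of bilinear forms with kernel
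$e^{-2i\theta\,x\cdot y}$. We take $\theta$ near a multiple of $\pi/\ell$, for a
large prime $\ell$. Flatness implies that a sum of boundedly many codewords is
spread over most of the dimensions of $\Z_\ell^n$, and this makes the bilinear
forms exponentially small. It is the only step that goes outside the linear
program.

\subsection{Benchmark exponents and the formal statement}

Let $A_2(n,d)$ be the largest size of a code in $\{0,1\}^n$ with minimum
distance at least $d$. Write $|x|$ for Hamming weight, and call $f$
\emph{radial} if $f(x)$ depends only on $|x|$. Put
$\wh f(\xi)=\sum_xf(x)(-1)^{\xi\cdot x}$. Delsarte's bound is
\[
 A_2(n,d)\le\LP(n,d)=\min\Bigl\{\frac{2^nf(0)}{\wh f(0)}:\
 f\text{ radial},\ \wh f\ge0,\ \wh f(0)>0,\ f(x)\le0\text{ for }|x|\ge d\Bigr\}.
\]
The two exponents are
\[
 R_2(\delta)=\limsup_n\tfrac1n\log_2A_2(n,\lceil\delta n\rceil),\qquad
 R_D(\delta)=\limsup_n\tfrac1n\log_2\LP(n,\lceil\delta n\rceil).
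\]
Salmon \cite[Theorem~1.1]{Sal26b} proves that the second is a limit and
evaluates it by complete elliptic integrals. In particular,
$R_D(\frac12-\frac1\pi)=\frac12$.

The main theorem of \cite{GJL26} is
$R_2\le\kappa_{\rm best}=\min\{\kappa_{\rm CW},\kappa_{\rm HC}\}$. Here
$\kappa_{\rm CW}$ is the constant-weight exponent of \cite{OAI26}, and
$\kappa_{\rm HC}=\kappa_{\rm ch}^{[1]}$ is the first honeycomb member of the
Horn--channel hierarchy $\kappa_{\rm ch}^{[j]}$. All of these are upper bounds
for $R_D$; see \cite[Section~1]{Sal26a} and \cite[Remark~1.2]{Sal26b}. At
$\delta=\frac12-\frac1\pi$, the successive records are $0.50177\ldots$
\cite{MRRW77}, $0.50055\ldots$ \cite{OAI26}, $0.50034\ldots$ for
$\kappa_{\rm HC}$, and $\frac12$.

\begin{theorem}[The Delsarte Rate Is Never Attained]\label{thm:main}
For every $0<\delta<1/2$ there is $\epsilon_\delta>0$ such that
\[
 R_2(\delta)\le R_D(\delta)-\epsilon_\delta .
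\]
\end{theorem}

Together with the results just quoted, this gives
\[
 R_2(\delta)<R_D(\delta)
 \le\min\bigl\{\kappa_{\rm CW}(\delta),\inf_j\kappa_{\rm ch}^{[j]}(\delta)\bigr\}
 \le\kappa_{\rm best}(\delta)\qquad(0<\delta<1/2),
\]
and $A_2(n,\lceil\delta n\rceil)\le
2^{-\epsilon_\delta n+o(n)}\,\LP(n,\lceil\delta n\rceil)$.

\subsection{Historical context and related work}

\paragraph{The optimum of the linear program.}
Lower bounds on $R_D$ go back to Samorodnitsky \cite{Sam01}. The closest
predecessor of this paper is Salmon's solution \cite{Sal26a,Sal26b}, whose lower
bound adapts the mass-concentration method of \cite[Chapter~1]{OAI26}. The
obstacle problem of Section~\ref{sec:extremal}, its elliptic solution, and
Lemma~\ref{lem:LP} are due to Salmon. We rederive them because we need boundary
information in a particular form. Salmon's matching upper bound comes from
channels. We work instead with polynomials whose zeros lie on two circles,
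since these can be perturbed. Potentials with $V(\zeta)\le V(|\zeta|)$ were
related to positivity of coefficients by Bergweiler and Eremenko \cite{BE15}.
Earlier estimates for distance distributions appear in \cite{KL95,ABL01}.

\paragraph{Stronger relaxations and arithmetic constraints.}
Semidefinite bounds \cite{Sch05}, higher-order programs for linear codes
\cite{CJJ22,LL23}, and the anchored hierarchy of \cite{GJL26} strengthen
Delsarte's program at finite length. To our knowledge, none has been shown to
lower its exponent. Better exponents are known for self-dual codes
\cite{Rai03}. Our argument is closer in spirit to Lloyd's integrality condition
for perfect codes \cite{Llo57} and Ward's theorem on divisible codes
\cite{War81}, but it tolerates a small exponential loss in code size.

\paragraph{Two-source extractors.}
The inner product has exponentially small bias on independent sources of
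entropy rate above one half \cite{CG88}. Bourgain \cite{Bou05} passed this
threshold by using H\"older's inequality to replace each source by a sum of
independent copies; see also \cite{Rao07}. We borrow that device, and obtain
the required growth of sums from flatness. We localize codes around a random
center as in the Elias--Bassalygo argument \cite{Bas65}.

\subsection{Proof overview}

\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item We encode test functions by subharmonic potentials. A detection lemma
shows that any nonnegative sequence has a test polynomial that sees its largest
weighted entry without cancellation.
\item We construct the extremal potential $U$ and find an arc of frequencies
corresponding to distances beyond the Elias threshold.
\item Applying the detection lemma on both sides of the MacWilliams identity
gives flatness.
\item Flatness and the bilinear estimate exclude oscillation on a subarc.
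\item We raise $U$ on that subarc and read off a smaller rate.
\end{enumerate}

\paragraph{Scope and conventions.}
The proof uses standard potential theory \cite{Ran95}, Hoeffding's inequality,
and the first MRRW bound in the form
$R_D(\delta)\le H_2(\frac12-\sqrt{\delta(1-\delta)})$. It uses no numerical
computation. From now on rates are in nats, $\Ent$ is the binary entropy in
nats, and $\norm{\cdot}_1,\norm{\cdot}_2$ refer to counting measure. Error terms
$o(n)$ are uniform in all weights. Addition modulo two is written $\oplus$.

\paragraph{Organization.}
Sections~\ref{sec:potentials}--\ref{sec:strict} carry out steps (i)--(v) in
order.

\section{Potentials and a detection lemma}\label{sec:potentials}

A radial function $f$ corresponds to the homogeneous polynomial
\[
 Q(a,b)=\sum_xf(x)a^{n-|x|}b^{|x|}=\sum_{w=0}^nq_wa^{n-w}b^w .
\]
Its transform $\wh f$ corresponds to $\wh Q(a,b)=Q(a+b,a-b)$, whose
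coefficients we call $\wh q_j$. Put
\[
 V_1(a,b)=\ln\max\{|a|,|b|\},\qquad
 V_0(a,b)=\ln\max\{|a+b|,|a-b|\}-\ln2 .
\]
The triangle inequality, applied to $f$ and to $\wh f$, gives
\begin{equation}\label{eq:two-bounds}
 |Q|\le\norm f_1e^{nV_1},\qquad |Q|\le\norm{\wh f}_1e^{nV_0}.
\end{equation}

\subsection{Potentials and coefficient profiles}

Let $\Sigma\subset\C$ be the union of the unit circle and the imaginary axis.

\begin{definition}
A \emph{potential} is a continuous function $V:\C^2\setminus\{0\}\to\R$ with
\[
 V(za,zb)=V(a,b)+\ln|z|,\qquad V(a,b)=V(a,-b)=V(b,a),
\]
such that $V(\zeta):=V(1,\zeta)$ is subharmonic on $\C$ and harmonic off
$\Sigma$. It is \emph{monotone} if $V(1)=0$, the function
$\theta\mapsto V(e^{i\theta})$ is nonincreasing on $[0,\pi/2]$, and the Riesz
measure of $V$ charges the imaginary axis.
\end{definition}

Both $V_0$ and $V_1$ are potentials, and $V_0$ is monotone. The function
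$t(\zeta)=-(1-\zeta^2)^2/(4\zeta^2)$ has the orbits $\{\pm\zeta^{\pm1}\}$ as its
fibers. It maps the unit circle onto $[0,1]$, with
$t(e^{i\theta})=\sin^2\theta$, and the imaginary axis onto $[1,\infty]$. By the
Riesz representation theorem, every potential therefore has the form
\begin{equation}\label{eq:riesz}
 V=c_V+\frac14\int_{[0,\infty]}\ln|P_t|\,d\nu(t),\qquad
 P_t(a,b)=\frac{(a^2-b^2)^2+4ta^2b^2}{1+t},
\end{equation}
where $\nu$ is a probability measure without atoms. In particular,
$V(\bar\zeta)=V(\zeta)$. The \emph{rate} and the \emph{dual} of $V$ are
\[
 r_V=V(0)+\ln2,\qquad \wh V(a,b)=V(a+b,a-b)-r_V .
\]
Since $\wh P_t=4P_{1/t}$, the dual is a potential. It satisfies $\wh V(1)=0$,
and its measure is the image of $\nu$ under $t\mapsto1/t$.

Let $n$ run through an infinite set of multiples of four, and let $Q_n$ be
homogeneous of degree $n$. We write $Q_n\prec V$ if $\ln|Q_n|\le nV+o(n)$
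uniformly on $\C^2\setminus\{0\}$. For monotone $V$, define the \emph{profile}
\[
 \phi_V(u)=\phi_V(1-u)=\inf_{0<s\le1}\{V(s)-u\ln s\}\qquad(0\le u\le\tfrac12).
\]

\begin{lemma}\label{lem:profile}
Let $V$ be monotone.
\begin{enumerate}[label=(\alph*),leftmargin=2.2em]
\item For $0<s<1$, the function $\theta\mapsto V(se^{i\theta})$ is strictly
decreasing on $[0,\pi/2]$ and has negative second derivative at $0$.
\item The slope $\sd_V(s)=sV'(s)$ increases strictly on $(0,1)$ from $0$ to a
limit $\delta_V\le1/2$, called the \emph{edge}. The profile is continuous,
$\phi_V(0)=V(0)$, and $\phi_V=0$ on $[\delta_V,1-\delta_V]$. For
$0<u<\delta_V$, the infimum is attained where $\sd_V(s)=u$, and
$\phi_V'(u)=\ln(1/s)>0$.
\item If $Q_n\prec V$, then $|q_w|\le e^{n\phi_V(w/n)+o(n)}$.
\item There are real polynomials $Q_n\prec V$, even in $b$ and symmetric in
$a,b$, with the following property. For every $\gamma>0$ and all large $n$,
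we have $q_w=e^{n\phi_V(w/n)+o(n)}>0$ for all even $w$ with
$\gamma\le w/n\le\delta_V-\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the variable $z=\zeta^2$, the Riesz decomposition on the unit disk writes
$V$ as the Poisson integral of its boundary values plus
\[
 \int_{(0,1)}\ln\Bigl|\frac{z+x}{1+xz}\Bigr|\,dm(x),\qquad\text{where}\qquad
 \Bigl|\frac{z+x}{1+xz}\Bigr|^2=1-\frac{(1-x^2)(1-|z|^2)}{|1+xz|^2}
\]
and $m$ is a nonzero positive measure. On a circle $|z|=\text{const}$, the
Poisson integral is a convolution of two symmetric nonincreasing functions of
the angle, so it is itself symmetric and nonincreasing. The displayed
integrand has positive derivative with respect to $\cos\arg z$. This proves (a).

By (a) and harmonicity, $V(s)$ is a strictly convex function of $\ln s$ on
$(0,1)$. Its slope tends to $0$ as $s\downarrow0$ because $V(0)$ is finite. The
identity $V(1/s)=V(s)-\ln s$ and convexity of the maximum of $V$ over circles
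give $\delta_V\le1-\delta_V$. The rest of (b) is Legendre duality. Part (c) is
Cauchy's estimate on $|\zeta|=s$, applied to $Q_n(b,a)$ when $w>n/2$.

For (d), take $Q_n=e^{nc_V}\prod_{i=1}^{n/4}P_{t_i}$, where the empirical
measures of the $t_i$ converge weakly to $\nu$. Truncating $\ln|P_t|$ from below
in \eqref{eq:riesz} and applying Dini's theorem on the unit sphere of $\C^2$
shows that $Q_n\prec V$. Near the segment $(0,1)$, the functions
$\frac1n\log Q_n(1,\zeta)$ converge locally uniformly to an analytic function
with real part $V$. Choose $s$ with $s\,\partial_s\ln Q_n(1,s)=w$, and apply
Cauchy's formula on $|\zeta|=s$. By (a), the integral is exponentially
concentrated near the nondegenerate saddle points $\pm s$. These contribute
equally when $w$ is even. Laplace's method gives, uniformly on the stated range,
\[
 q_w=(2+o(1))\,\frac{Q_n(1,s)\,s^{-w}}{\sqrt{2\pi n\,s\,\sd_V'(s)}} .\qedhere
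\]
\end{proof}

\subsection{Detecting the largest weighted entry}

For a monotone potential $V$ and $0\le\tau\le1$, put
\[
 V^\tau=(1-\tau)V+\tau V_0 .
\]
This is monotone, with slope $(1-\tau)\sd_V(s)+\tau s/(1+s)$ and edge
$(1-\tau)\delta_V+\tau/2$.

Write $\bar w=\min\{w,n-w\}/n$. For an array $0\le x_w=x^{(n)}_w\le e^{O(n)}$,
define
\[
 \kappa_V(x)=\limsup_n\frac1n\ln\max_{w\text{ even}}x_we^{n\phi_V(w/n)} .
\]
Let $\kappa^0_V(x)$ be the limit, as $\gamma\downarrow0$, of the same quantity
with the maximum restricted to $\bar w\le\gamma$.

\begin{lemma}[Detection]\label{lem:detect}
Let $V\ge V_0$ be monotone, and suppose $\kappa_V(x)>\kappa_V^0(x)$. For every
$\eta>0$ there are $Q_n\prec V$ with
\[
 \limsup_n\frac1n\ln\Bigl|\sum_wx_wq_w\Bigr|\ge\kappa_V(x)-\eta .
\]
\end{lemma}

\begin{proof}
Write $\kappa=\kappa_V(x)$ and $\kappa^0=\kappa^0_V(x)$, and assume
$\eta<\kappa-\kappa^0$. Our polynomials will be even in $b$, so only even $w$
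matter. Put $y_w=x_we^{n\phi_V(w/n)}$, and let $w_n$ maximize
$y_we^{\eta n\bar w}$. Pass to a subsequence that realizes $\kappa$ and along
which $\bar w_n\to u$ and $\frac1n\ln y_{w_n}\to\kappa_1$. Then
$\kappa_1\ge\kappa-\eta/2>\kappa^0$, so $u>0$. By maximality, for each
$\gamma>0$,
\begin{equation}\label{eq:slope}
 y_w\le e^{n(\kappa_1-\eta\gamma)+o(n)}\qquad\text{whenever }\bar w\ge u+\gamma .
\end{equation}

If $u=1/2$, take $Q_n=2^{-n-1}((a+b)^n+(a-b)^n)\prec V_0\le V$. Its coefficients
are nonnegative and $q_{w_n}=e^{o(n)}$, which suffices.

Suppose $u<1/2$. For small $\gamma\in(0,u)$, we choose $\tau$ so that
\begin{equation}\label{eq:tau}
 \delta_{V^\tau}\ge u+2\gamma,\qquad
 \phi_{V^\tau}(u)\ge\phi_V(u)-\eta\gamma/2 .
\end{equation}
If $u<\delta_V$, take $\tau=0$. Otherwise, take $\tau$ with
$\delta_{V^\tau}=u+2\gamma$. In this case $\phi_V(u)=0$ and
$\phi_{V^\tau}(u)\ge-2\gamma\ln(1/s)$, where $\sd_{V^\tau}(s)=u$. For each fixed
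$s'<1$, the difference $\delta_{V^\tau}-\sd_{V^\tau}(s')$ is bounded below by a
positive constant independent of $\tau$. Hence $s\to1$ as $\gamma\to0$, and
\eqref{eq:tau} holds for small $\gamma$.

Take $Q_n\prec V^\tau\le V$ from Lemma~\ref{lem:profile}(d). The terms $x_wq_w$
with $\gamma\le\bar w\le u+\gamma$ are nonnegative, and the term $w_n$ is at
least $e^{n(\kappa_1-\eta\gamma/2)+o(n)}$. Every term has modulus at most
$y_we^{o(n)}$. The terms with $\bar w>u+\gamma$ are thus exponentially smaller
by \eqref{eq:slope}. So are those with $\bar w<\gamma$, when $\gamma$ is small,
because $\kappa^0<\kappa_1$. Finally,
$\kappa_1-\eta\gamma/2\ge\kappa-\eta$.
\end{proof}

\section{The extremal potential}\label{sec:extremal}

\subsection{Solution of the obstacle problem}

The following potentials solve Salmon's obstacle problem \cite{Sal26b}.

\begin{proposition}\label{prop:U}
For each $0<\delta<1/2$ there is a potential $U_\delta$, of rate
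$r(\delta)\in(0,\ln2)$, with these properties.
\begin{enumerate}[label=(\alph*),leftmargin=2.2em]
\item $U_\delta\le\min\{V_1,r(\delta)+V_0\}$. Every potential, and every function
$\frac1n\ln|Q|$ with $Q$ homogeneous of degree $n$, that lies below this minimum
also lies below $U_\delta$.
\item $U_\delta$ and $\wh U_\delta$ are monotone and at least $V_0$. The edge of
$U_\delta$ is $\delta$.
\item The function $r$ is continuous and strictly decreasing. For
$\delta<\delta'$ we have $0\le U_\delta-U_{\delta'}\le r(\delta)-r(\delta')$.
\item There is $\theta_\delta\in(0,\pi/2]$, continuous in $\delta$, such that
$U_\delta(e^{i\theta})=0$ for $|\theta|\le\theta_\delta$. For
$|\theta|<\theta_\delta$, the function $U_\delta$ is smooth up to the circle
from each side. Its inner and outer radial derivatives are $\sd(\theta)<1/2$ and
$1-\sd(\theta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
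\step{Step 1: an explicit measure.}
Fix $0<k\le1$. On $\C\setminus([0,k^2]\cup[1,\infty))$, using principal square
roots, put $S(t)=\sqrt{1-k^2/t}\big/\sqrt{1-t}$ and
\[
 J_0(t)=\frac1\pi\int_0^{k^2}\sqrt{\frac{1-x}{x(k^2-x)}}\,\frac{dx}{t-x},\qquad
 J_1(t)=\frac1\pi\int_1^\infty\sqrt{\frac{x-1}{x(x-k^2)}}\,\frac{dx}{x-t}.
\]
Cauchy's formula gives $1/(tS)=J_0-J_1$. Define
\[
 G=-SJ_1=\frac1t-SJ_0 .
\]
On the upper side of both cuts, $S=i|S|$. The first expression for $G$ on
$(0,k^2)$ and the second on $(1,\infty)$ show that $G(t)=\int d\nu(x)/(t-x)$,
where
\[
 \pi\nu'(t)=\begin{cases}|S(t)|J_1(t),&0<t<k^2,\\
 |S(t)|J_0(t),&t>1.\end{cases}
\]
Both densities are positive. Since $G(t)=1/t+O(|t|^{-3/2})$, the total mass is
one. The same expressions show that $\operatorname{Re}G=0$ on $(0,k^2)$, that
$G<0$ on $(k^2,1)$, and that $\operatorname{Re}G=1/t$ on $(1,\infty)$.

\step{Step 2: the obstacle.}
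Let $F(t)=\int\ln|1-t/x|\,d\nu(x)$ and
$U(\zeta)=\frac12\ln|\zeta|+\frac14F(t(\zeta))$. This has the form
\eqref{eq:riesz}. It is continuous, because $\nu'$ has at worst inverse
square-root singularities and is $O(t^{-3/2})$ at infinity. Since
$F'=\operatorname{Re}G$, the function $F$ vanishes on $[0,k^2]$, decreases on
$[k^2,1]$, and equals $F(1)+\ln t$ on $[1,\infty)$.

On the circle, $U(e^{i\theta})=\frac14F(\sin^2\theta)$, so $U$ is monotone. On
the imaginary axis, $V_0=\frac12\ln|\zeta|+\frac14\ln t-\frac12\ln2$. Hence
$U-V_0$ is constant there, equal to
\begin{equation}\label{eq:rk}
 r_U=\frac12\ln2-\frac14\int_{k^2}^1S(t)J_1(t)\,dt .
\end{equation}
Thus $\wh U$ vanishes on the circle and is monotone as well.

The maximum principle, applied on the two sides of the circle and on the two
sides of the axis, gives $U\le\min\{V_1,r_U+V_0\}$. Equality holds on the
support of the Riesz measure. The maximum principle on the complement of this
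support in the Riemann sphere now proves (a) for $U$. Changing variables proves
(a) for $\wh U$, whose rate is $\ln2-r_U$. Both rates are below $\ln2$ by
Lemma~\ref{lem:profile}(b), so both are positive. Therefore $V_0$ lies below both
obstacles, and $U,\wh U\ge V_0$.

\step{Step 3: the radial derivatives.}
The contact arc is $|\theta|\le\arcsin k$ for $U$, and $|\theta|\le\pi/2$ for
$\wh U$. Smoothness on its interior follows from Schwarz reflection. By
symmetry, the inner and outer derivatives add up to one. Their difference is
$2\pi$ times the density of the Riesz measure with respect to $d\theta$. With
$t=\sin^2\theta$, this gives
\begin{equation}\label{eq:d}
 1-2\sd(\theta)=\begin{cases}
 \sqrt{k^2-t}\;J_1(t)&\text{for }U,\\[1mm]
 t^{-1}\sqrt{1-k^2t}\;J_0(1/t)&\text{for }\wh U.\end{cases}
\end{equation}
Let $D=\sqrt{1-k^2\sin^2\varphi}$, and let $\langle\cdot\rangle$ denote the
average over $0\le\varphi\le\pi/2$. Substituting $x=1/\sin^2\varphi$ in $J_1$ and
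$x=k^2\sin^2\varphi$ in $J_0$, and letting $t\to0$, gives
\begin{equation}\label{eq:edges}
 1-2\delta_U=k\langle\cos^2\varphi/D\rangle,\qquad
 1-2\delta_{\wh U}=\langle D\rangle .
\end{equation}
As $k$ runs through $(0,1]$, the first quantity increases from $0$ to $2/\pi$,
and the second decreases from $1$ to $2/\pi$. For $\delta\ge\frac12-\frac1\pi$,
let $U_\delta$ be the potential $U$ with edge $\delta$. For smaller $\delta$, let
it be the potential $\wh U$ with edge $\delta$. This proves (a), (b), and (d).

Continuity of $r$ follows from \eqref{eq:rk}; both branches tend to
$\frac12\ln2$ as $k\to1$. If $r(\delta)\le r(\delta')$, then
$U_\delta\le U_{\delta'}$ by (a), and comparing left derivatives at $1$ gives
$\delta\ge\delta'$. Hence $r$ is strictly decreasing. The two inequalities in (c)
follow by applying (a) to $U_{\delta'}$ and to
$U_\delta-r(\delta)+r(\delta')$.
\end{proof}

\begin{lemma}[Salmon]\label{lem:LP}
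For $0<\delta<1/2$, we have $r(\delta)\le R_D(\delta)\ln2$.
\end{lemma}

\begin{proof}
Let $\delta'>\delta$, and suppose that
$\LP(n,\lceil\delta n\rceil)\le e^{nr(\delta')}$ for arbitrarily large $n$.
Normalize an optimal $f$ by $\norm f_1=1$. Then $\wh f(0)\le1$, so
$\norm{\wh f}_1=2^nf(0)\le e^{nr(\delta')}$. By \eqref{eq:two-bounds} and
Proposition~\ref{prop:U}(a), $|Q|\le e^{nU_{\delta'}}$. Cauchy's estimate makes
$\sum_{w<\delta n}|q_w|$ exponentially small, since the edge is
$\delta'>\delta$. The remaining coefficients are nonpositive. Thus
$\wh f(0)=\sum_wq_w\to-1$, a contradiction. Now let $\delta'\downarrow\delta$.
\end{proof}

\subsection{An arc beyond the Elias threshold}

If $\Ent(p)>\ln2-r(\delta)$, then a Hamming sphere of radius $pn$ contains, on
average, exponentially many words of a code of rate $r(\delta)$. Two typical
points of the sphere have relative distance $2p(1-p)$. We need frequencies at
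which $\sd(\theta)$ exceeds this distance.

\begin{lemma}\label{lem:arc}
For every $0<\delta<1/2$ there are $p<1/2$ and $\theta\in(0,\theta_\delta)$ with
\[
 \Ent(p)>\ln2-r(\delta),\qquad \delta<2p(1-p)<\sd(\theta).
\]
\end{lemma}

\begin{proof}
Let $p_0<1/2$ satisfy $\Ent(p_0)=\ln2-r(\delta)$. It suffices to find $\theta$
with $\sd(\theta)>\max\{\delta,2p_0(1-p_0)\}$. If $\delta\ge\frac12-\frac1\pi$,
then \eqref{eq:d} gives $\sd(\theta)\to1/2$ as $\theta\uparrow\theta_\delta$,
and we are done.

Otherwise $U_\delta=\wh U$ for some $k<1$. Put $k'=\sqrt{1-k^2}$, so that
$\langle D^{-2}\rangle=1/k'$. By \eqref{eq:d} and Cauchy--Schwarz,
\[
 \lim_{\theta\uparrow\pi/2}\bigl(1-2\sd(\theta)\bigr)
 =k'\langle1/D\rangle\le\sqrt{k'}<\frac{1+k'}2 .
\]
Since $D\ge\cos^2\varphi+k'\sin^2\varphi$, we have
$1-2\delta=\langle D\rangle\ge(1+k')/2$.

Next put $\sigma=1-2\delta_U$. Lemma~\ref{lem:LP} and the first MRRW bound give
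$\Ent(p_0)=r(\delta_U)\le\Ent\bigl((1-\sqrt{1-\sigma^2})/2\bigr)$. By
\eqref{eq:edges} and Cauchy--Schwarz,
\[
 \sigma^2\le\tfrac12\langle k^2\cos^2\varphi/D^2\rangle
 =\tfrac12\bigl(1-k'^2\langle D^{-2}\rangle\bigr)=\frac{1-k'}2 .
\]
Therefore $1-4p_0(1-p_0)=(1-2p_0)^2\ge1-\sigma^2\ge(1+k')/2$. Any $\theta$ close
to $\pi/2$ has the required property.
\end{proof}

\section{Flatness of the distance distribution}\label{sec:flat}

Fix $\delta$, and write $U=U_\delta$ and $r=r(\delta)$. Choose codes
$\cC_n\subseteq\{0,1\}^n$ of distance at least $\delta n$, along a sequence of
lengths, with $\frac1n\ln|\cC_n|\to r_\cC:=R_2(\delta)\ln2$. After shortening at
most three times and keeping the larger parity class, we may assume that
$4\mid n$ and that all distances are even. Define the \emph{deficit}
\[
 \Delta=r-r_\cC .
\]
By Lemma~\ref{lem:LP}, Theorem~\ref{thm:main} follows once we prove $\Delta>0$.

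\subsection{The tilted MacWilliams identity}

Let $\rho=2^{-n}|\cC_n|$. With $v$ uniform on the cube, put
\[
 g(z)=\rho^{-2}\Pr[v\in\cC_n,\ v\oplus z\in\cC_n],\qquad
 h(\xi)=\bigl|\E_{x\in\cC_n}(-1)^{\xi\cdot x}\bigr|^2 .
\]
Then $g(z)=\sum_\xi h(\xi)(-1)^{\xi\cdot z}$. Write $g_w$ and $h_j$ for the
averages over words of weight $w$ and $j$. We have $0\le g_w\le g_0=1/\rho$ and
$0\le h_j\le h_0=1$. Moreover, $g_w=0$ when $w$ is odd or $0<w<\delta n$. For
every $Q$,
\begin{equation}\label{eq:MW}
 \sum_wg_wq_w=\sum_jh_j\wh q_j .
\end{equation}

For $0<\lambda<1$, put $\alpha=(1-\lambda)/2$ and
$h^\lambda(\xi)=\E\,h(\xi\oplus\xi')$, where $\xi'$ has independent
Bernoulli$(\alpha)$ coordinates. Since $\lambda^{|z|}=\E(-1)^{\xi'\cdot z}$ and
$\lambda^{n-|z|}=\E(-1)^{|\xi'|+\xi'\cdot z}$, we obtain
\begin{equation}\label{eq:tilt}
 \sum_wg_w\lambda^wq_w=\sum_jh_j^\lambda\wh q_j,\qquad
 \Bigl|\sum_wg_w\lambda^{n-w}q_w\Bigr|\le\sum_jh_j^\lambda|\wh q_j| .
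\end{equation}
Nonnegativity of $h$ also gives
\begin{equation}\label{eq:harnack}
 h^\lambda_{j\pm1}\ge\frac{\alpha}{1-\alpha}h_j^\lambda,\qquad
 h^\lambda_j\ge\alpha^j(1-\alpha)^{n-j},\qquad
 h^\lambda_j\ge(1-\alpha)^nh_j .
\end{equation}

\begin{lemma}\label{lem:kappa}
Let $V$ be a potential with $V(1)=0$ such that $\wh V$ is monotone and
$\wh V\ge V_0$. Put $\kappa(V,\lambda)=r_V+\kappa_{\wh V}(h^\lambda)$.
\begin{enumerate}[label=(\alph*),leftmargin=2.2em]
\item $\kappa^0_{\wh V}(h^\lambda)<\kappa_{\wh V}(h^\lambda)$, and neither
quantity changes if odd indices are included.
\item If $Q_n\prec V$, then
$\sum_jh_j^\lambda|\wh q_j|\le e^{n\kappa(V,\lambda)+o(n)}$.
\item $\displaystyle V(\lambda)\le\kappa(V,\lambda)\le
\sup_{Q_n\prec V}\ \limsup_n\frac1n\ln\Bigl|\sum_wg_w\lambda^wq_w\Bigr|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality in \eqref{eq:harnack} shows that parity is irrelevant. By
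Lemma~\ref{lem:profile}(b), there is $\gamma>0$ with
$\phi_{\wh V}'\ge1+\ln\frac{1-\alpha}\alpha$ on $(0,2\gamma]$. If
$\bar\jmath\le\gamma$, then moving $j$ by $\lfloor\gamma n\rfloor$ toward $n/2$
multiplies $h_j^\lambda e^{n\phi_{\wh V}(j/n)}$ by at least
$e^{\lfloor\gamma n\rfloor}$. This proves (a).

The relation $Q_n\prec V$ is equivalent to $e^{-nr_V}\wh Q_n\prec\wh V$. Hence
(b) follows from Lemma~\ref{lem:profile}(c). The upper bound in (c) follows from
(a), Lemma~\ref{lem:detect} applied to $\wh V$, and \eqref{eq:tilt}. For the
lower bound, take $s=\alpha/(1-\alpha)$ and $j/n\to\sd_{\wh V}(s)$. The second
inequality in \eqref{eq:harnack} gives
\[
 \kappa_{\wh V}(h^\lambda)\ge\ln(1-\alpha)+\wh V(s)
 =\wh V(1-\alpha,\alpha)=V(\lambda)-r_V .\qedhere
\]
\end{proof}

\subsection{The flatness bound}

\begin{proposition}\label{prop:flat}
Uniformly over radial functions $f$ and weights $w$,
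\begin{align}
 \Bigl|\sum_zg(z)f(z)\Bigr|
 &\le e^{n\Delta+o(n)}\max\{\norm f_1,\ e^{-nr}\norm{\wh f}_1\},\label{eq:flat-f}\\
 g_w&\le e^{n(\Delta-\phi_U(w/n))+o(n)} .\label{eq:flat-g}
\end{align}
\end{proposition}

\begin{proof}
Fix $\delta'<\delta$ and $0<\lambda<1$. Put $V=U_{\delta'}$,
$\Delta'=r_V-r_\cC$, and $\kappa=\kappa(V,\lambda)$. We first prove
$\kappa\le\Delta'$. Suppose instead that $\kappa>\Delta'$, and choose $\tau>0$
so small that
\begin{equation}\label{eq:tau2}
 \delta_{V^\tau}\le\delta,\qquad \tau r_V\le(1-2\delta)\ln(1/\lambda).
\end{equation}

\step{Step 1: a strict gain on the dual side.}
Let $Q_n\prec V^\tau$. For $|\zeta|=s\le1$, we have $V_0(1+\zeta,1-\zeta)=0$ and
$r_V=-\wh V(0)$. Hence
\[
 \tfrac1n\ln|\wh Q_n(1,\zeta)|
 \le r_V+\wh V(s)-\tau\bigl(\wh V(s)-\wh V(0)\bigr)+o(1).
\]
The same bound holds for $\wh Q_n(\zeta,1)$. Apply Cauchy's estimate at the
radius $s$ defining $\phi_{\wh V}(j/n)$. For $\bar\jmath\ge\gamma>0$, this radius
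is bounded away from zero, so the term containing $\tau$ gives a fixed
exponential saving. For $\bar\jmath<\gamma$ with $\gamma$ small,
Lemma~\ref{lem:kappa}(a) gives such a saving. Thus there is $\kappa'<\kappa$,
independent of $Q_n$, with
$\sum_jh_j^\lambda|\wh q_j|\le e^{n\kappa'+o(n)}$.

\step{Step 2: a bound on the primal side.}
Put $x_w=g_w(\lambda^w+\lambda^{n-w})$. By Step 1 and \eqref{eq:tilt},
$|\sum_wx_wq_w|\le e^{n\kappa'+o(n)}$ whenever $Q_n\prec V^\tau$. Also
$\kappa^0_{V^\tau}(x)\le\Delta'$, because $x_w\le2/\rho$ and
$\phi_{V^\tau}(0)\le r_V-\ln2$. Lemma~\ref{lem:detect} therefore gives
\begin{equation}\label{eq:xbound}
 x_we^{n\phi_{V^\tau}(w/n)}\le e^{n\kappa''+o(n)},\qquad
 \kappa''=\max\{\kappa',\Delta'\}<\kappa .
\end{equation}

\step{Step 3: the contradiction.}
Let $Q_n\prec V$. We claim that every term of $\sum_wg_w\lambda^wq_w$ has modulus
at most $e^{n\kappa''+o(n)}$. The term $w=0$ is at most $e^{n\Delta'+o(n)}$, and
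those with $0<w<\delta n$ vanish. For $\delta\le w/n\le1-\delta$, both
$\phi_V$ and $\phi_{V^\tau}$ vanish, so \eqref{eq:xbound} applies directly. For
$w>(1-\delta)n$, we have $g_w\lambda^w\le\lambda^{(1-2\delta)n}x_w$. Also
$\phi_V\le\phi_{V^\tau}+\tau r_V$, since $V-V_0\le r_V$. Now \eqref{eq:tau2} and
\eqref{eq:xbound} prove the claim. Lemma~\ref{lem:kappa}(c) gives
$\kappa\le\kappa''$, a contradiction.

\step{Step 4: removing the auxiliary parameters.}
Let $Q_n\prec U$. Since $U\le U_{\delta'}$, Lemma~\ref{lem:kappa}(b),
\eqref{eq:MW}, and \eqref{eq:harnack} give
\[
 \Bigl|\sum_wg_wq_w\Bigr|\le(1-\alpha)^{-n}e^{n\Delta'+o(n)} .
\]
Letting $\lambda\uparrow1$ and $\delta'\uparrow\delta$ improves the right side to
$e^{n\Delta+o(n)}$. By \eqref{eq:two-bounds} and Proposition~\ref{prop:U}(a),
this applies to every sequence of radial functions with $\norm f_1\le1$ and
$\norm{\wh f}_1\le e^{nr}$. Choosing the worst such function for each $n$ proves
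\eqref{eq:flat-f}. Finally, $\kappa^0_U(g)\le\Delta$, so Lemma~\ref{lem:detect}
gives $\kappa_U(g)\le\Delta$. This is \eqref{eq:flat-g}.
\end{proof}

Taking $f$ constant shows that $\Delta\ge0$. To make this strict, we use the
fact that $g$ is the autocorrelation of a nonnegative function.

\section{An arithmetic bound on oscillation}\label{sec:arith}

\subsection{A bilinear estimate modulo a large prime}

Let $B_p$ be the product Bernoulli$(p)$ measure on $\{0,1\}^n$. Fix an integer
$m\ge1$, and let $Z$ be uniform on $\{0,\dots,m-1\}^n$. For a nonnegative
function $\mu$ on the cube, define
\[
 \Xi_p(\mu)=\sum_{y\in\{0,\dots,m\}^n}\frac{(\mu*Z)(y)^2}{(B_p*Z)(y)},
\]
where $*$ is convolution in $\Z^n$ with the law of $Z$. This measures how far
$\mu$ is from $B_p$ after smoothing. Summing one coordinate at a time gives
\begin{equation}\label{eq:K}
 \Xi_p(\mu)=\sum_{x,x'}\mu(x)\mu(x')\prod_{i=1}^nK_p(x_i,x_i'),\qquad
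 K_p=\Bigl(1-\frac1m\Bigr)\begin{pmatrix}1&1\\1&1\end{pmatrix}
 +\frac1m\begin{pmatrix}\frac1{1-p}&0\\0&\frac1p\end{pmatrix}.
\end{equation}

\begin{lemma}\label{lem:bilinear}
Fix $0<p<1/2$, a prime $\ell\ge(4m)^3$, and a primitive $\ell$-th root of unity
$\omega$. There is $c_0>0$ such that
\[
 \Bigl|\sum_{x,y}\mu(x)\mu'(y)\psi(x)\psi'(y)\,\omega^{x\cdot y}\Bigr|
 \le2e^{-c_0n}\sqrt{\Xi_{p'}(\mu)\,\Xi_{p''}(\mu')}
\]
for all $n$, all $p',p''\in[p,1-p]$, all $\mu,\mu'\ge0$, and all complex
functions with $|\psi|,|\psi'|\le1$.
\end{lemma}

\begin{proof}
By homogeneity, assume that $\mu$ and $\mu'$ are probability measures. Then
$\Xi=\Xi_{p'}(\mu)$ and $\Xi'=\Xi_{p''}(\mu')$ are at least one.

Choose $N$ so that a sum of $N$ differences of independent Bernoulli$(p')$ bits
takes each value modulo $\ell$ with probability at most $2/\ell$. One $N$ works
for all $p'\in[p,1-p]$, because the nontrivial Fourier coefficients of one
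difference are uniformly bounded away from one in modulus. Let
\[
 X=x^1+\dots+x^N-x^{N+1}-\dots-x^{2N}\in\Z_\ell^n,
\]
with the $x^i$ drawn independently from $\mu$. Define $Y$ in the same way from
$\mu'$, and $X^\circ$ from $B_{p'}$. All these variables and $Z$ are
independent.

\step{Step 1: H\"older amplification.}
Let $\mathcal B$ be the left side of the asserted inequality. Jensen's
inequality and expansion of the even powers give
\begin{align*}
 \mathcal B^{2N}
 &\le\E_x\bigl|\E_y\psi'(y)\omega^{x\cdot y}\bigr|^{2N}
 \le\E_Y\bigl|\E_x\omega^{x\cdot Y}\bigr|,\\
 \mathcal B^{4N^2}
 &\le\E_Y\bigl|\E_x\omega^{x\cdot Y}\bigr|^{2N}=\E\,\omega^{X\cdot Y}.
\end{align*}

\step{Step 2: replacing one summand at a time.}
Let $x\sim\mu$ and $x^\circ\sim B_{p'}$. For every $A\subseteq\Z_\ell^n$,
Cauchy--Schwarz gives
\[
 \Pr[\pm x+Z\in A]\le\Xi^{1/2}\Pr[\pm x^\circ+Z\in A]^{1/2}.
\]
For the minus sign, we use that $-Z$ is distributed as a translate of $Z$. The
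inequality persists when an independent vector is added on both sides, by
conditioning and Jensen's inequality. Applying it $2N$ times yields
\begin{equation}\label{eq:replace}
 \Pr[X+Z\in A]\le\Xi\cdot\Pr[X^\circ+Z\in A]^{4^{-N}} .
\end{equation}

\step{Step 3: heavy values are rare.}
Call a value of $X$ \emph{heavy} if its probability exceeds $\ell^{-2n/3}$. Let
$A$ be the set of heavy values plus $\{0,\dots,m-1\}^n$. Then
$|A|\le(m\ell^{2/3})^n$. Every value of $X^\circ+Z$ has probability at most
$(2/\ell)^n$, so
\[
 \Pr[X^\circ+Z\in A]\le(2m\ell^{-1/3})^n\le2^{-n}.
\]
By \eqref{eq:replace}, $X$ is heavy with probability at most
$\Xi\,2^{-n/4^N}$. The same argument applies to $Y$.

\step{Step 4: the remaining values.}
With heavy values removed, the laws of $X$ and $Y$ have $2$-norm at most
$\ell^{-n/3}$. The character matrix of $\Z_\ell^n$ has operator norm
$\ell^{n/2}$. Therefore
\[
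 \mathcal B^{4N^2}\le\ell^{-n/6}+(\Xi+\Xi')\,2^{-n/4^N}
 \le3\,\Xi\,\Xi'\,2^{-n/4^N}.
\]
The lemma follows with $c_0=(\ln2)/(N^24^{N+1})$.
\end{proof}

\subsection{Localizing the code}

Call $w$ \emph{central} if $\delta n\le w\le(1-\delta)n$.

\begin{proposition}\label{prop:osc}
Let $p<1/2$ satisfy $\Ent(p)>\ln2-r$ and $u_1:=2p(1-p)>\delta$. Let
$u_1<u_2<1/2$, and let $I_0\subset(0,\pi/2)$ be a nonempty open interval. There
are $\theta_0\in I_0$, $c_1>0$, and weights $\chi_w=\chi_w^{(n)}\in[0,1]$, all
independent of the codes, such that
\begin{enumerate}[label=(\alph*),leftmargin=2.2em]
\item $1-\chi_w\le e^{-c_1n+o(n)}$ whenever $\bar w\ge u_2$;
\item $\bigl|\sum_{w\ \mathrm{central}}g_w\chi_w\zeta^w\bigr|
\le e^{n(\Delta-c_1)+o(n)}$, uniformly for $\zeta=e^{i\theta_0+\varsigma}$ with
$\varsigma\in\C$ and $|\varsigma|\le c_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $0<\eta\le u_1-\delta$ with $\Ent(p)-2\eta\ge\ln2-r$, and an integer
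$m\ge1/\eta$. Take a prime $\ell\ge(4m)^3$ so large that $I_0$ contains a
multiple $\theta_0$ of $\pi/\ell$. Then $\omega=e^{-2i\theta_0}$ is a primitive
$\ell$-th root of unity. Let $c_0$ be given by Lemma~\ref{lem:bilinear}.

We will twice use the expansion
\begin{equation}\label{eq:expand}
 e^{\varsigma|z|}=\prod_{i=1}^n
 \Bigl(\frac{1+e^\varsigma}2+\frac{1-e^\varsigma}2(-1)^{z_i}\Bigr).
\end{equation}
It expresses $e^{\varsigma|z|}$ as a combination of characters whose coefficients
have total modulus at most $e^{|\varsigma|n}$. For real $\varsigma$, the total
is exactly $\max\{1,e^{\varsigma n}\}$.

\step{Step 1: the weights.}
For $p'\in[p,1-p]$, obtain $B^*_{p'}$ from $B_{p'}$ by deleting all atoms larger
than $e^{-n(\Ent(p)-\eta)}$. By Hoeffding's inequality, the deleted mass is at
most $e^{-c_2n}$, with $c_2>0$ independent of $p'$. For $u\in[u_1,1-u_1]$, define
$p'\in[p,1-p]$ by $u=p+p'(1-2p)$, and put
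\[
 f_u(z)=\sum_{x\oplus y=z}B_p^*(x)B^*_{p'}(y),\qquad
 \chi_w=(n+1)\int_{u_1}^{1-u_1}\sum_{|z|=w}f_u(z)\,du .
\]
The function $f_u$ is radial, $0\le f_u\le B_u$, and
$\norm{B_u-f_u}_1\le2e^{-c_2n}$. We also have
\[
 (n+1)\int_0^1\binom nwu^w(1-u)^{n-w}\,du=1,\qquad
 \binom nwu^w(1-u)^{n-w}\le e^{-2n(u-w/n)^2}.
\]
Hence $\chi_w\in[0,1]$, and (a) holds for
$c_1\le\min\{c_2,2(u_2-u_1)^2\}$.

\step{Step 2: the local codes are smooth on average.}
For a center $v$, define
\[
 \mu_{v,p'}(x)=\rho^{-1}\mathbf 1[v\oplus x\in\cC_n]\,B^*_{p'}(x).
\]
By \eqref{eq:K}, $\E_v\,\Xi_{p'}(\mu_{v,p'})=\sum_zg(z)f(z)$, where
\[
 f(z)=\sum_{x\oplus x'=z}B^*_{p'}(x)B^*_{p'}(x')\prod_iK_{p'}(x_i,x_i').
\]
This function is radial and nonnegative, with
$\norm f_1\le\Xi_{p'}(B_{p'})=1$. Since $K_{p'}$ is positive semidefinite,
$\wh f\ge0$. The mean of $K_{p'}(x_1,x_1)$ under $B_{p'}$ is $1+1/m$, so
\[
 \norm{\wh f}_1=2^nf(0)\le2^ne^{-n(\Ent(p)-\eta)}(1+1/m)^n\le e^{nr}.
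\]
Now \eqref{eq:flat-f} gives $\E_v\,\Xi_{p'}(\mu_{v,p'})\le e^{n\Delta+o(n)}$,
uniformly in $p'$.

\step{Step 3: the full sum.}
The definition of $g$ gives
\[
 \sum_zg(z)f_u(z)\zeta^{|z|}
 =\E_v\sum_{x,y}\mu_{v,p}(x)\mu_{v,p'}(y)\,\zeta^{|x\oplus y|}.
\]
Since $|x\oplus y|=|x|+|y|-2x\cdot y$, we have
\[
 \zeta^{|x\oplus y|}
 =e^{i\theta_0|x|}e^{i\theta_0|y|}\,\omega^{x\cdot y}\,e^{\varsigma|x\oplus y|}.
\]
Expand the last factor by \eqref{eq:expand}, and apply Lemma~\ref{lem:bilinear}
to each term. Cauchy--Schwarz in $v$ and Step 2 give
\begin{equation}\label{eq:full}
 \Bigl|\sum_zg(z)f_u(z)\zeta^{|z|}\Bigr|\le e^{n(\Delta-c_0+|\varsigma|)+o(n)}.
\end{equation}

\step{Step 4: removing noncentral weights.}
By Cauchy--Schwarz and Parseval,
\[
 \norm{\wh f_u}_1\le2^n\norm{B_p^*}_2\norm{B^*_{p'}}_2
 \le2^ne^{-n(\Ent(p)-\eta)}\le e^{n(r-\eta)}.
\]
Put $f_\pm(z)=f_u(z)e^{\pm\eta(|z|-un)}$. Then $\norm{\wh f_\pm}_1\le e^{nr}$ by
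\eqref{eq:expand}, and $\norm{f_\pm}_1\le e^{\eta^2n/8}$ by Hoeffding's lemma. If
$|z|$ is not central, then $\bigl||z|-un\bigr|\ge\eta n$, so
$f_u(z)\le e^{-\eta^2n}(f_+(z)+f_-(z))$. By \eqref{eq:flat-f}, the noncentral
terms in \eqref{eq:full} have total modulus at most
$e^{n(\Delta-7\eta^2/8+|\varsigma|)+o(n)}$. Subtract them and integrate over $u$.
This proves (b) for $c_1\le\min\{c_0/2,\eta^2/4\}$.
\end{proof}

\section{Strict improvement over the Delsarte rate}\label{sec:strict}

\subsection{Raising the potential on an arc}

We fix the parameters in the following order. Lemma~\ref{lem:arc} provides $p$,
numbers
\[
 \delta<u_1=2p(1-p)<u_2<u_3<\tfrac12,
\]
and an open interval $I_0$, with closure in $(0,\theta_\delta)$, such that
$\sd(\theta)>u_3$ on $\overline{I_0}$. By Proposition~\ref{prop:U}(d), there is
$s_0<1$ with
\begin{equation}\label{eq:dent}
 U(se^{i\theta})\le u_3\ln s\qquad(s_0\le s\le1,\ \theta\in\overline{I_0}).
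\end{equation}
Take $\theta_0$, $c_1$, and $\chi_w$ from Proposition~\ref{prop:osc}. Let
$I\subset I_0$ be a closed interval centered at $\theta_0$, of positive length
at most $c_1$. Write $\widetilde I$ and $\widetilde I_0$ for the unions of the
four images of $I$ and $I_0$ under $\theta\mapsto\pm\theta,\ \pi\pm\theta$.
Finally, choose $\delta'>\delta$ with $\theta_{\delta'}>\sup I_0$, and put
\[
 L=U-U_{\delta'},\qquad \Lambda=r-r(\delta')>0,\qquad \beta=\tfrac12-\delta .
\]
Then $0\le L\le\Lambda$ and $L(0)=\Lambda$.

The map $\sigma=(\zeta-\zeta^{-1})/(2i)$ sends the right half of the unit disk
conformally onto the upper half-plane. It sends $e^{i\theta}$ to $\sin\theta$,
and $s\in(0,1)$ to $iv$ with $v=(s^{-1}-s)/2$. In this coordinate, $L$ is the
Poisson integral of an even function $L^*\ge0$ on $\R$. This function is not
identically zero, and it vanishes for $|\sigma|\le\sigma_1:=\sin(\sup I_0)$.

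Let $\Phi$ be the Poisson integral of a smooth even function $\Phi^*\ge0$
supported in $\pm\sin I$, normalized by
\[
 \frac1\pi\int_\R\frac{\Phi^*(\sigma)}{\sigma^2}\,d\sigma
 =\frac1\pi\int_\R\frac{L^*(\sigma)}{\sigma^2}\,d\sigma=:M>0 .
\]
Since $\Phi^*$ is even, $\Phi$ extends continuously to the Riemann sphere by
invariance under $\zeta\mapsto-\zeta$ and $\zeta\mapsto1/\zeta$. We regard it as
a function of $b/a$. It is nonnegative and harmonic off $\Sigma$, and it
vanishes on $\Sigma$ outside the arcs $\widetilde I$.

The ratio $\sigma^2/(v^2+\sigma^2)$ increases with $|\sigma|$. The supports of
$\Phi^*$ and $L^*$ are separated by $\sigma_1$, so Poisson's formula gives
\[
 \Phi(s)\le\frac{Mv\sigma_1^2}{v^2+\sigma_1^2}\le L(s)\qquad(0<s<1).
\]
Moreover, $\Phi(s)/v$ and $L(s)/v$ both tend to $M$ as $s\uparrow1$. Thus
$\Psi=(1+\beta)\Phi-L$ satisfies
\begin{equation}\label{eq:Psi}
 \Psi\le\beta\Lambda\ \text{ on }[-1,1],\qquad
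 \Psi(s)>0\ \text{ for all $s<1$ close to }1 .
\end{equation}
For small $c>0$, define
\[
 W=U+c\Psi=(1-c)U+cU_{\delta'}+c(1+\beta)\Phi,\qquad \lambda=e^{-c\Lambda}.
\]

\begin{lemma}\label{lem:W}
For all sufficiently small $c>0$, the function $W$ is a potential satisfying the
hypotheses of Lemma~\ref{lem:kappa}, and $r_W=r-c\Lambda$. Every sequence
$Q_n\prec W$ satisfies
\begin{align}
 |q_w|&\le e^{o(n)}&&(\bar w\le u_2),\label{eq:q1}\\
 |q_w|&\le e^{n(\phi_U(w/n)+2\beta c\Lambda)+o(n)}&&(\bar w\le\delta).\label{eq:q2}
\end{align}
\end{lemma}

\begin{proof}
\step{Step 1: subharmonicity.}
Away from the arcs $\widetilde I$, the function $\Phi$ is subharmonic, since it
is nonnegative and vanishes wherever it is not harmonic. Along these arcs, $U$
and $\Phi$ are smooth from each side. The jump in the radial derivative of
$\Phi$ is bounded, while that of $U$ is $1-2\sd(\theta)$, which is bounded below
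by a positive constant. So $W$ is a potential for small $c$, and its Riesz
measure charges the circle.

We have $W(1)=0$ and $r_W=r-c\Lambda$, because $\Phi(0)=\Phi(1)=L(1)=0$. Hence
\[
 \wh W(a,b)=(1-c)\wh U(a,b)+c\,\wh U_{\delta'}(a,b)+c(1+\beta)\Phi(a+b,a-b).
\]
The last term is nonnegative and vanishes when $|a|=|b|$. Thus $\wh W$ is
monotone and $\wh W\ge V_0$.

\step{Step 2: bounds on an indented disk.}
Put $\Omega=\{se^{i\theta}:s_0<s\le1,\ \theta\in\widetilde I_0\}$, and let
$\mathcal K$ be its complement in the closed unit disk. Let $\partial\Omega$
denote the radial sides and inner arcs of $\Omega$. The function $\Phi$ is smooth
up to the circle and vanishes at the outer ends of the radial sides. Therefore
$\Psi\le C\ln(1/|\zeta|)$ on $\partial\Omega$, for some constant $C$. By
\eqref{eq:dent}, for small $c$,
\begin{equation}\label{eq:W1}
 W(\zeta)\le u_2\ln|\zeta|\qquad(\zeta\in\partial\Omega).
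\end{equation}
On the unit circle outside $\widetilde I$, we have $\Psi\le0$ and $W\le0$.
Together with \eqref{eq:Psi}, this shows that the compact set
$\mathcal K\cap\{\Psi\ge2\beta\Lambda\}$ avoids both the circle and the real
axis. On this set, $U(|\zeta|)-U(\zeta)$ has a positive lower bound by
Lemma~\ref{lem:profile}(a). Everywhere else in the disk it is nonnegative. Hence,
for small $c$,
\begin{equation}\label{eq:W2}
 W(\zeta)\le U(|\zeta|)+2\beta c\Lambda\qquad(\zeta\in\mathcal K).
\end{equation}

\step{Step 3: the coefficients.}
By symmetry in $a,b$, assume $u=w/n\le u_2$. For $0<s\le1$, apply Cauchy's
formula on the boundary of $\mathcal K\cap\{|\zeta|\le s\}$. On the part lying
in $\partial\Omega$, \eqref{eq:W1} gives
\[
 W(\zeta)-u\ln|\zeta|\le(u_2-u)\ln s\le U(s)-u\ln s,
\]
because $U(s)\ge\delta\ln s\ge u_2\ln s$. The rest of the contour lies on
$|\zeta|=s$. Taking $s=1$, where $W\le0$ on that part, proves \eqref{eq:q1}.
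Using \eqref{eq:W2} and optimizing over $s$ proves \eqref{eq:q2}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $c>0$ so small that Lemma~\ref{lem:W} applies, $\Psi(\lambda)>0$, and
\begin{equation}\label{eq:c}
 c\,(\norm\Psi_\infty+\Lambda)\le c_1/2 .
\end{equation}
We claim that every sequence $Q_n\prec W$ satisfies
\begin{equation}\label{eq:claim}
 \Bigl|\sum_wg_w\lambda^wq_w\Bigr|\le e^{n\Delta+o(n)}\lambda^{\delta n}.
\end{equation}

\step{Step 1: noncentral weights.}
The term $w=0$ has modulus at most
$\rho^{-1}e^{nW(0)+o(n)}=e^{n\Delta+o(n)}\lambda^n$. The terms with
$0<w<\delta n$ vanish. For $w>(1-\delta)n$, the bounds \eqref{eq:flat-g} and
\eqref{eq:q2} give
\[
 g_w\lambda^w|q_w|\le e^{n\Delta+o(n)}\lambda^{(1-\delta)n}\lambda^{-2\beta n}
 =e^{n\Delta+o(n)}\lambda^{\delta n}.
\]

\step{Step 2: central weights away from the arc.}
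For central $w$, write
\[
 q_w=\chi_wq_w^I+\chi_w(q_w-q^I_w)+(1-\chi_w)q_w,\qquad
 q_w^I=\frac1{2\pi}\int_{\widetilde I}Q_n(1,e^{i\theta})e^{-iw\theta}\,d\theta .
\]
Since $W\le0$ on the circle outside $\widetilde I$, we have
$|q_w-q_w^I|\le e^{o(n)}$. We also have $(1-\chi_w)|q_w|\le e^{o(n)}$. For
$\bar w\le u_2$, this is \eqref{eq:q1}. For $\bar w\ge u_2$, it follows from
Proposition~\ref{prop:osc}(a), the bound
$|q_w|\le e^{c\norm\Psi_\infty n+o(n)}$, and \eqref{eq:c}. For central $w$,
\eqref{eq:flat-g} gives $g_w\lambda^w\le e^{n\Delta+o(n)}\lambda^{\delta n}$.
Thus the last two summands contribute at most the right side of
\eqref{eq:claim}.

\step{Step 3: the arc.}
The first summand contributes at most
\[
 e^{c\norm\Psi_\infty n+o(n)}\max_{\theta\in\widetilde I}
 \Bigl|\sum_{w\ \mathrm{central}}g_w\chi_w(\lambda e^{-i\theta})^w\Bigr| .
\]
The numbers $g_w\chi_w$ are real and vanish for odd $w$, so this maximum equals
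the maximum of $|\sum g_w\chi_w(\lambda e^{i\theta})^w|$ over $\theta\in I$.
There, $|\ln\lambda+i(\theta-\theta_0)|\le c_1$. By
Proposition~\ref{prop:osc}(b) and \eqref{eq:c}, the contribution is at most
\[
 e^{n(\Delta-c_1+c\norm\Psi_\infty)+o(n)}\le e^{n\Delta+o(n)}\lambda^n .
\]
This proves \eqref{eq:claim}.

\step{Step 4: the gap.}
Lemma~\ref{lem:kappa}(c) and \eqref{eq:claim} give
$W(\lambda)\le\Delta+\delta\ln\lambda$. On the other hand, the edge of $U$ is
$\delta$, so
\[
 W(\lambda)=U(\lambda)+c\Psi(\lambda)\ge\delta\ln\lambda+c\Psi(\lambda).
\]
Hence $\Delta\ge c\Psi(\lambda)>0$. By Lemma~\ref{lem:LP},
\[
 R_2(\delta)=\frac{r(\delta)-\Delta}{\ln2}
 \le R_D(\delta)-\frac{c\,\Psi(\lambda)}{\ln2}.
\]
The theorem holds with $\epsilon_\delta=c\Psi(\lambda)/\ln2$.
\end{proof}

\section*{Conclusion}

Binary codes fall exponentially short of Delsarte's bound at every relative
distance in $(0,1/2)$. They therefore also fall exponentially short of the
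limit of the Horn--channel hierarchy. The obstruction is arithmetic: attaining
the bound requires an oscillation in the distance distribution that inner
products of codewords cannot produce.

The exact value of $R_2(\delta)$ remains open, and our result is far from
deciding whether it equals the Gilbert--Varshamov rate. The constant $c_0$ in
Lemma~\ref{lem:bilinear} is exponentially small in $N$, which is at least of
order $\ell^2$. We have not evaluated $\epsilon_\delta$, and we claim no change
to the tabulated digits of $R_D$ or to its leading order as $\delta\to1/2$. To
obtain a numerically visible gain by this method, one would need a much
stronger form of Proposition~\ref{prop:osc}, valid on a long interval of
frequencies.

\end{document}
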